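\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\Loc}{\mathsf{Loc}}
\newcommand{\Sec}{\mathsf{Sec}}
\newcommand{\Good}{\mathrm{Mod}^{\mathrm{good}}_F}
\newcommand{\mmod}{\text{-}\mathrm{mod}}
\newcommand{\la}{\langle}
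\newcommand{\ra}{\rangle}
\newcommand{\at}{\mathrm{at}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{On the Localization Theorem for Conical Symplectic Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Beilinson--Bernstein vanishing theorem for an arbitrary conical symplectic resolution: if the period of a quantization is dominant, then its good modules have no higher cohomology. For such a period, localization is an equivalence if and only if the algebra of global sections has finite global dimension. The periods at which vanishing fails form a union of hyperplanes. As an application, the canonical quantization of a conical symplectic singularity with a symplectic resolution is a simple algebra.
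\end{abstract}

\maketitle

\section{Introduction}

Beilinson and Bernstein \cite{BB} proved that a twisted $D$-module on a flag variety has no higher cohomology when the twist is dominant, and that taking global sections is an equivalence when the twist is also regular. Kashiwara and Rouquier \cite{KR} found an analogue for the Hilbert scheme of points in the plane, in which deformation quantizations, or $W$-algebras, play the role of differential operators. Bellamy and Kuwabara \cite{BeKu} treated hypertoric varieties. They obtained an equivalence for each parameter in the G.I.T.\ chamber at which the algebra of global sections has finite global dimension, and conjectured that finite global dimension is always equivalent to localization on some resolution.

All of these spaces are conical symplectic resolutions. In that generality, Braden, Proudfoot and Webster \cite{BPW} showed that localization holds after the parameter is shifted by a sufficiently large multiple of an ample class. Losev \cite{Lo4} confined the failure of derived localization to finitely many hyperplanes. Neither result gives a bound. Effective results have required extra structure. McGerty and Nevins \cite{MN1,MN2} assume that the resolution is a Hamiltonian reduction. Losev \cite{Lo5} proves an exactness theorem when there is a tilting bundle with a summand of rank one, and a complete localization theorem for quiver varieties of finite and affine type $A$. The goal of this paper is to prove the theorem for dominant parameters with no extra hypothesis.

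Let $Y$ be a conical symplectic singularity of dimension $2n$ with a symplectic resolution $X$, and put $\p=H^2(X,\C)$. Namikawa \cite{Na} constructed a finite set $\Delta=-\Delta$ of rational linear forms on $\p$, whose kernels are called \emph{walls}, such that each chamber $C$ of the real arrangement is the ample cone of a symplectic resolution $X_C$ of $Y$. We say that $\lambda\in\p$ is \emph{dominant} for $C$ if
\[
\la\alpha,\lambda\ra\notin\Q_{<0}\quad\text{for every $\alpha\in\Delta$ that is positive on $C$.}
\]
This holds whenever the real part of $\lambda$ lies in the closure of $C$, so every $\lambda$ is dominant for some chamber. Let $\W_\lambda$ be the $W$-algebra on $X_C$ with period $\lambda$. Its algebra $\U_\lambda$ of $\C^\times$-invariant global sections does not depend on $C$. Writing $\Good(\W_\lambda)$ for the category of good equivariant modules, we have adjoint functors
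\[
\begin{array}{ll}
\Loc:\U_\lambda\mmod\longrightarrow\Good(\W_\lambda), & \Loc(M)=\W_\lambda\otimes_{\U_\lambda}M,\\[2mm]
\Sec:\Good(\W_\lambda)\longrightarrow\U_\lambda\mmod, & \Sec(\M)=\Gamma(X_C,\M)^{\C^\times}.
\end{array}
\]
The main result is the following.

\begin{thm}\label{thm:main}
Let $\lambda$ be dominant for $C$.
\begin{enumerate}[(i)]
\item We have $H^i(X_C,\M)=0$ for every good $\W_\lambda$-module $\M$ and every $i>0$. In particular, $\Sec$ is exact and $\Sec\circ\Loc\simeq\mathrm{id}$.
\item The functors $\Loc$ and $\Sec$ are inverse equivalences if and only if $\U_\lambda$ has finite global dimension.
\item If $\chi$ is the class of an ample, globally generated line bundle on $X_C$, then $\Loc$ and $\Sec$ are inverse equivalences for the period $\lambda+n\chi$.
\end{enumerate}
\end{thm}

Along the way we prove that derived localization is equivalent to finite global dimension, which is \cite[Conjecture 1.3.1]{Lo5}. Together with the theorem, this shows that the statement conjectured by Bellamy and Kuwabara holds for all conical symplectic resolutions.

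\begin{cor}\label{cor:gldim}
For any $\lambda\in\p$ the following are equivalent.
\begin{enumerate}[(i)]
\item The algebra $\U_\lambda$ has finite global dimension.
\item The derived functors of $\Loc$ and $\Sec$ are inverse equivalences of bounded derived categories on some, equivalently every, $X_C$.
\item The functors $\Loc$ and $\Sec$ are inverse equivalences on some $X_C$.
\end{enumerate}
\end{cor}

We also determine the shape of the set of periods for which vanishing fails on $X_C$: it is a union of rational translates of walls (Theorem \ref{thm:pure}). Losev \cite[Conjecture 1.3.2]{Lo5} predicts that the locus of infinite global dimension is likewise a union of hyperplanes. We do not prove this, but Corollary \ref{cor:bound} gives an effective bound on that locus.

The period $0$ is dominant for every chamber. The algebra $\U_0$ is the \emph{canonical quantization} of $Y$. Losev, Mason-Brown and Matvieievskyi \cite[Conjecture 5.14]{LMM} conjectured that the canonical quantization of every conical symplectic singularity is simple. We prove this whenever a symplectic resolution exists.

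\begin{cor}\label{cor:simple}
The algebra $\U_0$ is simple.
\end{cor}

The paper is organized as follows. Section 2 collects facts about resolutions and their quantizations. Section 3 gives two criteria for $W$-affinity. Section 4 contains the main geometric input, Proposition \ref{prop:positive}. It rests on two observations about a sheaf supported on the fibres of a resolution. If the sheaf can be quantized, then its slope is given by the period. If it is globally generated, then its slope is positive, as one sees by pulling back along Frobenius. In section 5 we use this to compare cohomology on the two sides of a wall, and deduce the main results by passing from $-C$ to $C$ one wall at a time. This strategy goes back to Demazure's proof of Bott's theorem \cite{De}. Reduction to a single wall is also a basic tool of \cite{BL,Lo3,Lo5}. The canonical quantization is treated in section 6.

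\subsection{Convention}
We work over $\C$ in the Zariski topology. By the GAGA theorem of \cite{BPW}, the categories of good modules agree with their analytic counterparts. Modules are left modules, and \emph{torsion} means $\hbar$-power torsion unless another ring is named. Quantizations are labelled by their periods, which differ from the parameters of \cite{BeKu} by a fixed shift.

\section{$W$-algebras}

\subsection{Resolutions}
A \emph{conical symplectic resolution} is a smooth symplectic variety $X$ with an action of $\C^\times$ such that the symplectic form has weight $d>0$, the grading on $\C[X]$ is non-negative with $\C[X]_0=\C$, and $\pi:X\to Y=\mathrm{Spec}\,\C[X]$ is projective and birational. Put $\Lambda=\Pic X$, so that $\p=\Lambda\otimes\C$. We use the following results of Namikawa \cite{Na}, in the form given in \cite[\S 2.1]{Lo5}.

For each chamber $C$, the resolution $X_C$ is the central fibre of its universal Poisson deformation $\fX_C\to\p$. The varieties $\fX_C$ are smooth with trivial canonical bundle, and they are projective and birational over one affine variety $\fY$. Let $\fY^\circ$ be the smooth locus of $\fY\to\p$. It contains every fibre over the complement of the walls, and it is an open subset of each $\fX_C$ with complement of codimension at least two. This identifies $\Pic X_C=\Pic\fX_C$ with $\Lambda$, and $C$ is the ample cone. The line bundle with class $\chi\in\Lambda$ is written $\cO(\chi)$. We choose $\Delta$ to contain exactly two forms $\pm\alpha$ for each wall.

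\subsection{}\label{sub:contraction}
Let $C^+$ and $C^-$ be chambers with a common facet on the wall $\ker\alpha$, where $\alpha$ is positive on $C^+$. Write $\fX^\pm$ and $X^\pm$ for the corresponding varieties. An integral class in the relative interior of the facet is semi-ample, by the basepoint-free theorem. Its section ring defines projective birational morphisms
\[
\fX^+\xrightarrow{\ \rho^+\ }\fY'\xleftarrow{\ \rho^-\ }\fX^-
\]
over $\fY$. The wall is spanned by line bundles pulled back from $\fY'$. Hence a curve contracted by $\rho^\pm$, regarded as a linear form on $\p$, is a positive rational multiple of $\pm\alpha$.

By a \emph{contraction} $\rho:\fX\to\fY'$ we mean one of the maps $\rho^\pm$, or a map $\fX_C\to\fY$. Its central fibre $X\to Y'$ is a symplectic resolution of a normal variety. By \cite[Theorem 2.3, Lemma 2.11]{Kal}, $Y'$ is a finite union of locally closed symplectic leaves and $X\to Y'$ is semismall. Thus the preimage of a subvariety $S$ of codimension $2k$ has codimension at least $k$, and the general fibre over $S$ has dimension at most $k$. By the Kawamata--Viehweg theorem, a $\rho$-nef line bundle on $\fX$ or $X$ has no higher direct images.

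\subsection{Quantizations}\label{sub:quant}
The facts in this subsection are taken from \cite{BK1}, \cite[\S 2.3]{Lo1}, \cite[\S\S 3, 5.1, 6.3]{BPW} and \cite[\S\S 2.2, 2.4]{Lo3}. Each $\fX_C$ has a canonical quantization $\cQ$. This is a $\C^\times$-equivariant sheaf of flat, $\hbar$-adically complete $\C[\p][[\hbar]]$-algebras with $\cQ/\hbar\cQ=\cO$, where $\hbar$ has weight $d$. Its restriction to $\fY^\circ$ does not depend on $C$. The quotient
\[
\cQ_\lambda=\cQ\big/\big(t-\hbar\la t,\lambda\ra : t\in\p^*\big)
\]
is the quantization of $X_C$ with period $\lambda$. The sheaf $\cQ_0$ has an anti-automorphism which is the identity modulo $\hbar$ and sends $\hbar$ to $-\hbar$. On an open set with $H^1(\cO)=H^2(\cO)=0$, a quantization is determined by the restriction of its period.

The line bundle $\cO(\chi)$ lifts to an equivariant $\cQ$-bimodule $\B_\chi$, locally free of rank one on each side, with $tb-bt=\hbar\la t,\chi\ra b$ for $t\in\p^*$. As a left module, the lift is unique on any open set with $H^1(\cO)=0$. This applies to $\fY^\circ$, because $\fY$ is Cohen--Macaulay and $\fY\setminus\fY^\circ$ has codimension at least three. We may therefore take the $\B_\chi$, for all $C$, to be the direct images of a single bimodule on $\fY^\circ$. Put
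\[
\B_{\lambda,\chi}=\cQ_\lambda\otimes_{\cQ}\B_\chi .
\]
This is an invertible $(\cQ_\lambda,\cQ_{\lambda-\chi})$-bimodule. The twist $\N(\chi)=\B_{\lambda+\chi,\chi}\otimes_{\cQ_\lambda}\N$ is an equivalence from $\cQ_\lambda$-modules to $\cQ_{\lambda+\chi}$-modules.

The product $\frac12(ab+ba)$ on $\cQ_\lambda/\hbar^2$ is commutative and associative. It defines a first-order deformation of $X_C$, with Kodaira--Spencer class $\kappa_\lambda\in H^1(X_C,\Theta)$, where $\Theta$ is the tangent sheaf. This deformation is obtained from the family $\cQ/\hbar^2$ by setting $t=\hbar\la t,\lambda\ra$, so $\kappa_\lambda$ is an affine function of $\lambda$. The anti-automorphism of $\cQ_0$ gives $\kappa_0=-\kappa_0$. Therefore
\begin{equation}\label{eq:linear}
\text{the map $\lambda\mapsto\kappa_\lambda$ is linear.}
\end{equation}

\subsection{Coherent modules}\label{sub:coh}
Let $\rho$ be a contraction and $V\subset\fY'$ an affine open set. Put $X_V=X\cap\rho^{-1}(V)$ and $A(V)=\Gamma(\rho^{-1}(V),\cQ)$. The algebra $A(V)$ is Noetherian and complete, and $A(V)/\hbar=\C[V]$. The following standard facts are deduced from their commutative counterparts by completeness and Nakayama's lemma; see \cite[Chapter 1]{KS}.
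\begin{enumerate}[(a)]
\item If $\N$ is a coherent $\cQ$-module, then $H^i(\rho^{-1}(V),\N)$ is a finitely generated $A(V)$-module. Its formation commutes with the flat base change $A(V)\to A(V')$, for $V'\subset V$ affine open. It is zero if $\N$ is torsion-free and $H^i(\rho^{-1}(V),\N/\hbar\N)=0$.
\item If $\N$ is a locally free $\cQ_\lambda$-module and $Z\subset X$ is closed of codimension at least $k$, then the local cohomology sheaves $\mathscr{H}^i_Z(\N)$ vanish for $i<k$.
\end{enumerate}
Cohomology, with or without supports, commutes with inverting $\hbar$, since our spaces are Noetherian.

For a finitely generated $A(V)$-module $E$, let $\overline E$ be its quotient by torsion and put $\Ch(E)=\Supp(\overline E/\hbar\overline E)\subset V$. An affine open set $V'$ misses $\Ch(E)$ if and only if $A(V')\otimes_{A(V)}E$ is torsion.

\subsection{Categories of $W$-modules}
Put $\W_\lambda=\cQ_\lambda[\hbar^{-1/d}]$ and $\W_{\lambda,\chi}=\B_{\lambda,\chi}[\hbar^{-1/d}]$. An equivariant $\W_\lambda$-module is \emph{good} if it has an equivariant coherent $\cQ_\lambda[\hbar^{1/d}]$-lattice. The algebra $\widehat\U_\lambda=\Gamma(X_C,\W_\lambda)$ is obtained from the Rees algebra of $\U_\lambda$ by completing and inverting $\hbar$. The cohomology of a lattice is the completion of its $\C^\times$-finite part. It follows that $\widehat\U_\lambda$ is faithfully flat over $\U_\lambda$, and that for good $\M$ we have
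\begin{equation}\label{eq:hat}
R\Gamma(X_C,\M)=\widehat\U_\lambda\otimes_{\U_\lambda}R\Sec(\M).
\end{equation}

\begin{defn}
We say that \emph{vanishing holds} for $(\lambda,C)$ if $H^i(X_C,\M)=0$ for all good $\W_\lambda$-modules $\M$ and all $i>0$.
\end{defn}

\begin{lem}\label{lem:generators}
Every good $\W_\lambda$-module on $X_C$ is a quotient of a finite direct sum of modules $\W_{\lambda,-\chi}$ with $\chi$ ample. Vanishing holds for $(\lambda,C)$ if and only if these modules have no higher cohomology.
\end{lem}

\begin{proof}
Let $\N$ be a lattice in $\M$. For $\chi$ sufficiently ample, $\N(\chi)/\hbar$ has no higher cohomology and is generated by finitely many homogeneous sections. These lift to generators of $\N(\chi)$, which become invariant after multiplication by powers of $\hbar^{1/d}$. Twisting back gives the first claim. The second follows by descending induction on the cohomological degree.
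\end{proof}

\subsection{Harish-Chandra bimodules}
An $A(V)$-bimodule $E$ is \emph{Harish-Chandra} if it is finitely generated on the left, $\C[[\hbar]]$ acts centrally, and $[A(V),E]\subset\hbar E$. For $a\in A(V)$ with image $f\in\C[V]$, the operator $\hbar^{-1}[a,-]$ on $\overline E$ induces an operator $\nabla_f$ on $\overline E/\hbar\overline E$ satisfying
\begin{equation}\label{eq:leibniz}
\nabla_f(gm)=\{f,g\}m+g\nabla_f(m).
\end{equation}

\begin{lem}\label{lem:HC}
Let $E$ be Harish-Chandra with $\Ch(E)\subset Y'$. Then each component of $\Ch(E)$ is the closure in $V$ of a symplectic leaf. Every bimodule endomorphism of $E$ acts on $E[\hbar^{-1}]$ as an operator that is algebraic over $\C((\hbar))$.
\end{lem}

\begin{proof}
We may assume that $E=\overline E$. Put $G=E/\hbar E$. The annihilator of a module with operators (\ref{eq:leibniz}) is a Poisson ideal, and so are its minimal primes. As $Y'$ has finitely many leaves, the first claim follows.

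Let $\mathfrak q$ be a maximal associated prime of $G$. The $\mathfrak q$-power torsion of $G$ is $\nabla$-stable, so $\mathfrak q$ is Poisson. The submodule killed by $\mathfrak q$ is then $\nabla$-stable and torsion-free over $\C[V]/\mathfrak q$. Repeating this, we filter $G$ by $\nabla$-stable submodules so that each subquotient $G'$ is torsion-free over the coordinate ring of a leaf closure. Let $L$ be the function field of that leaf. The homomorphisms $G\to G'$ commuting with $\nabla$ embed in the space of flat vectors of the finite-dimensional $L$-space $\Hom_{\C[V]}(G,G')\otimes L$. The only elements of $L$ killed by all Hamiltonian vector fields are the constants. By the usual argument with a shortest linear relation, flat vectors that are independent over $\C$ are independent over $L$. Hence $\End_\nabla(G)$ is finite-dimensional.

The ring $R$ of bimodule endomorphisms of $E$ is $\hbar$-adically separated, and $R/\hbar R$ embeds in $\End_\nabla(G)$. So $R$ is finite over $\C[[\hbar]]$.
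\end{proof}

\section{$W$-Affinity}

In this section we fix a chamber $C$, write $X=X_C$, and give two criteria for $\Sec$ to be an equivalence.

\subsection{Finite global dimension}
The first criterion adapts the indecomposability argument of \cite{BKR,BK2}. For Hamiltonian reductions, part (i) below is due to McGerty and Nevins \cite{MN1}. Other known cases are listed in \cite[\S\S 1.4--1.5]{Lo5}.

\begin{thm}\label{thm:affinity}
Let $\lambda\in\p$.
\begin{enumerate}[(i)]
\item The functors $L\Loc$ and $R\Sec$ are inverse equivalences of bounded derived categories if and only if $\U_\lambda$ has finite global dimension.
\item If vanishing holds for $(\lambda,C)$, then $\Sec$ is exact and $\Sec\circ\Loc\simeq\mathrm{id}$.
\item The functors $\Loc$ and $\Sec$ are inverse equivalences if and only if vanishing holds for $(\lambda,C)$ and $\U_\lambda$ has finite global dimension.
\end{enumerate}
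\end{thm}

\begin{proof}
(i) It is known that derived localization implies finite global dimension; see \cite[\S 1.3]{Lo5}. Conversely, assume that $\U_\lambda$ has finite global dimension. Since $R\Sec(\W_\lambda)=\U_\lambda$, we have $R\Sec\circ L\Loc\simeq\mathrm{id}$. We must show that the counit is an isomorphism.

Let $\cP=\W_{\lambda,-\chi}$ with $\chi$ ample. We claim that the map
\begin{equation}\label{eq:duality}
R\Hom_{\W_\lambda}(\cP,\W_\lambda)\longrightarrow R\Hom_{\widehat\U_\lambda}(R\Gamma(\cP),\widehat\U_\lambda)
\end{equation}
induced by $R\Gamma$ is an isomorphism. It arises by extension of scalars from the analogous map for $\B_{\lambda,-\chi}$ and $\cQ_\lambda$. Both sides of that map have finitely generated cohomology over $\Gamma(\cQ_\lambda)$, so by Nakayama's lemma we may reduce modulo $\hbar$. The reduction is
\[
R\Hom_X(\cO(-\chi),\cO_X)\longrightarrow R\Hom_Y(R\pi_*\cO(-\chi),\cO_Y).
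\]
This is an isomorphism by Grothendieck duality, because $\pi^!\cO_Y\simeq\cO_X$ and $R\pi_*\cO_X=\cO_Y$.

Put $\cP'=L\Loc(R\Sec(\cP))$ and complete the counit to a triangle $\cP'\to\cP\to\cP''$. By (\ref{eq:hat}) and (\ref{eq:duality}), $R\Hom(\cP'',\W_\lambda)=0$. The complex $R\Sec(\cP)$ is perfect, so $R\Hom(\cP'',\cP')=0$ and $\cP\simeq\cP'\oplus\cP''$. Now $\End(\cP)=\widehat\U_{\lambda+\chi}^{\mathrm{opp}}$ is a domain, so one summand is zero. Since $\cO(\chi)$ has sections and no higher cohomology, $\Hom(\cP,\W_\lambda)\ne0$. Therefore $\cP''=0$. Both derived functors have bounded amplitude, so Lemma \ref{lem:generators} shows that the counit is an isomorphism on every good module.

(ii) Exactness follows from (\ref{eq:hat}). The unit is then a map of right exact functors which is an isomorphism on free modules.

(iii) Sufficiency follows from (i) and (ii). If $\Sec$ is an equivalence, then every good module is a quotient of a finite sum of copies of $\W_\lambda$, and vanishing follows by descending induction. Moreover $\Loc$ is exact, so the derived functors are inverse equivalences and (i) applies.
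\end{proof}

\subsection{Shifting}
The second criterion does not involve the global dimension.

\begin{prop}\label{prop:shift}
Let $\cO(\chi)$ be ample and globally generated. If vanishing holds for $(\lambda+j\chi,C)$ for $0\le j\le n$, then $\Sec$ is an equivalence for the period $\lambda+n\chi$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:affinity}(ii), $\Sec$ kills the kernel and cokernel of the counit. It therefore suffices to show that a good $\W_\lambda$-module $\M$ with $\Gamma(\M(n\chi))=0$ is zero.

Lift generating sections of $\cO(\chi)$ to sections $b_1,\dots,b_N$ of $\B_{\lambda+(j+1)\chi,\chi}$. Near any point one of them is a generator. Hence $m\mapsto(b_i\otimes m)_i$ embeds $\M(j\chi)$ in $\M((j+1)\chi)^N$. It follows that $R\Gamma(\M(j\chi))=0$ for $0\le j\le n$.

Suppose that $\M\ne0$. Let $\N$ be a lattice, put $F=\N/\hbar\N$, and let $y$ be a generic point of $\pi(\Supp F)$. The function
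\[
P(j)=\sum_i(-1)^i\,\mathrm{length}_{\cO_{Y,y}}H^i(X,F(j\chi))_y
\]
is a non-zero polynomial. Its degree is at most $n$, because the fibres of $\pi$ have dimension at most $n$. For $0\le j\le n$, each $H^i(X,\N(j\chi))$ is killed by a power of $\hbar$. The kernel and cokernel of $\hbar$ on it therefore have the same length at $y$, and the long exact sequence gives $P(j)=0$. So $P$ has $n+1$ zeros, a contradiction.
\end{proof}

\section{Chern Characters}

\subsection{}
Fix a contraction $\rho$ and an affine open set $V\subset\fY'$. The aim of this section is to prove the following positivity property of the period.

\begin{prop}\label{prop:positive}
Let $E$ be a Harish-Chandra $A(V)$-bimodule killed on the left by $t-\hbar\la t,\lambda\ra$ for all $t\in\p^*$. Let $\N$ be the quotient by torsion of the sheaf $\cQ_\lambda\otimes_{A(V)}E$ on $X_V$. Suppose that $\rho(\Supp\N)$ contains a component $S$ of $\Ch(E)$ of positive codimension in $Y'$. Then there is a non-zero effective $1$-cycle $\gamma$ on $X$, contracted by $\rho$, such that $\la\gamma,\lambda\ra\in\Q_{>0}$.
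\end{prop}

We first prove two lemmata, one on global generation and one on quantization.

\subsection{Globally generated sheaves}
Let $\overline T$ be a smooth projective scheme of pure dimension $2k\ge 2$, and let $T\subset\overline T$ be an open set with trivial canonical bundle. Let $J\subset\cO_T$ be an ideal generated by global functions on $T$, whose zero scheme $Z$ is projective of dimension $k$. Let $H$ be a line bundle on $\overline T$ that is ample and globally generated on $Z$. Assume that $H^{-1}|_T$ has a section $s$ that is not identically zero on any component of $T$.

\begin{lem}\label{lem:frobenius}
Let $F$ be a globally generated coherent sheaf on $T$ whose support lies in $Z$ and has dimension $k$. Then $\int_{\overline T}\ch_{k+1}(F)H^{k-1}>0$.
\end{lem}

\begin{proof}
For a coherent sheaf $G$ supported set-theoretically on $Z$, put
\[
e_0(G)=\int\ch_k(G)H^k,\qquad e_1(G)=\int\ch_{k+1}(G)H^{k-1}.
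\]
Both are additive, and $e_1(G\otimes H)=e_1(G)+e_0(G)$. Since $T$ has trivial canonical bundle, Riemann--Roch shows that the Hilbert polynomial of $G$ is
\[
e_0(G)\frac{m^k}{k!}+e_1(G)\frac{m^{k-1}}{(k-1)!}+\cdots .
\]
The hypotheses and the Hilbert polynomial of $F$ are preserved by spreading out and general specialization. We may therefore work over an algebraically closed field of characteristic $p>0$.

Choose a finite map $\phi:Z\to\mathbb P^k$ with $\phi^*\cO(1)=H$, and an integer $b$ such that $(\phi_*\cO_Z)(b)$ is globally generated. If $G$ is a globally generated $\cO_Z$-module, then $(\phi_*G)(b)$ is globally generated and so has non-negative degree. Its second Hilbert coefficient is then non-negative, that is,
\begin{equation}\label{eq:weak}
e_1(G)\ge-b\,e_0(G).
\end{equation}
The $J$-adic filtration shows that (\ref{eq:weak}) holds, with the same $b$, for every globally generated sheaf $G$ on $T$ with support in $Z$.

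For $q$ a power of $p$, let $G_q$ be the pull-back of such a $G$ by the $q$-th power Frobenius map. It is globally generated and has the same support. Frobenius is flat and multiplies $\ch_j$ by $q^j$. So (\ref{eq:weak}) for $G_q$ reads $q^{k+1}e_1(G)\ge-bq^ke_0(G)$. Letting $q\to\infty$ gives
\begin{equation}\label{eq:nonneg}
e_1(G)\ge0.
\end{equation}

Finally, let $G$ be the image of $s:F_q\otimes H\to F_q$. Both $G\otimes H^{-1}$ and $F_q/G$ are globally generated. By (\ref{eq:nonneg}),
\[
q^{k+1}e_1(F)=e_1(F_q)\ge e_1(G)\ge e_0(G).
\]
Let $\eta$ be the generic point of a $k$-dimensional component of $\Supp F$. The stalk $(F_q)_\eta$ surjects onto $\cO_\eta/\mathfrak m_\eta^{[q]}$, and $s\notin\mathfrak m_\eta^{[q]}$ for large $q$. For such $q$ we have $G_\eta\neq0$, so $e_0(G)>0$.
\end{proof}

\subsection{Quantizable sheaves}
Let $X^\circ\subset X$ be open, and let $F$ be a coherent sheaf on $X^\circ$ supported in a closed set $Z$ of codimension at least $k\ge1$. Let $\at:F\to F\otimes\Omega[1]$ be its Atiyah class. Since $R\mathscr{H}om(F,F)$ is supported in $Z$, the traces of the iterates of $\at$ are classes
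\[
\tau_j=\mathrm{tr}(\at^j)\in H^j_Z(X^\circ,\Omega^{\otimes j}).
\]
Their antisymmetrizations are, up to universal constants, the components $\ch_j(F)\in H^j_Z(X^\circ,\Omega^j)$ of the Chern character. All of these vanish for $j<k$, by depth. We map $\p$ to $H^1(X^\circ,\Omega^1)$ by extending $\chi\mapsto\ch_1(\cO(\chi))$ linearly. Let $\Pi$ be the Poisson bivector, and write $\iota$ for contraction.

The next lemma is a first-order statement which allows arbitrary singular support. For bundles on smooth subvarieties, related constraints appear in \cite{BGKP,Ba}. A vanishing theorem for Chern characters of quantizable sheaves, due to Baranovsky and Ginzburg, is used in \cite{MSY}.

\begin{lem}\label{lem:index}
Suppose that $F=\N/\hbar\N$ for a torsion-free coherent $\cQ_\lambda$-module $\N$ on $X^\circ$. Then
\[
\iota_\Pi\big(\ch_{k+1}(F)-\lambda\wedge\ch_k(F)\big)=0\quad\text{in }H^{k+1}_Z(X^\circ,\Omega^{k-1}).
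\]
\end{lem}

\begin{proof}
The signs written $\pm$ below do not depend on $F$ or $\lambda$.

\emph{Step 1.} Regard $\Pi$ and $\kappa_\lambda$ as morphisms $\Omega\otimes\Omega\to\cO$ and $\Omega\to\cO[1]$. We first check the obstruction formula (compare \cite{To})
\begin{equation}\label{eq:obstruction}
\Pi\circ\at^2=\pm2\,\kappa_\lambda\circ\at\quad\text{in }\Ext^2(F,F).
\end{equation}
On an affine cover, choose algebra splittings $s_i:\cO\to\cQ_\lambda/\hbar^2$ for the symmetrized product. Then
\[
s_i(f)s_i(g)=s_i(fg)+\tfrac\hbar2\{f,g\},\qquad s_i-s_j=\hbar\kappa_{ij},
\]
where the cocycle $(\kappa_{ij})$ represents $\kappa_\lambda$. Let $(I^\bullet,\partial)$ be an injective resolution of $F$. By the bar resolution, $\Ext^\bullet(F,F)$ is computed by the total complex of \v Cech cochains with values in the sheaves $\mathscr{H}om_\C(\cO^{\otimes q}\otimes F,I^p)$, tensor products being over $\C$. The Atiyah class is represented by $(f,m)\mapsto\pm m\otimes df$. Hence $\Pi\circ\at^2$ and $\kappa_\lambda\circ\at$ are represented by $\pm\{f,g\}m$ and $\pm\kappa_{ij}(f)m$.

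The sheaf $I^0$ is injective as a sheaf of vector spaces. So the inclusion of $F=\hbar\N/\hbar^2\N$ in $I^0$ extends to a $\C$-linear map $\psi:\N/\hbar^2\N\to I^0$. The map $\partial\psi$ descends to $\psi':F=\N/\hbar\N\to I^1$. Put
\[
\varphi_i(f,m)=\psi(s_i(f)\tilde m)-f\psi(\tilde m),
\]
where $\tilde m$ is any local lift of $m$. This does not depend on the lift, and
\begin{align*}
f\varphi_i(g,m)-\varphi_i(fg,m)+\varphi_i(f,gm)&=\tfrac12\{f,g\}m,\\
\varphi_i(f,m)-\varphi_j(f,m)&=\kappa_{ij}(f)m,\\
\partial\varphi_i(f,m)&=\psi'(fm)-f\psi'(m).
\end{align*}
The total coboundary of $((\varphi_i),\pm\psi')$ gives (\ref{eq:obstruction}).

\emph{Step 2.} Let $R:\Omega\to\Omega\otimes\Omega[1]$ be the Atiyah class of $\Omega$, and let $\sigma$ exchange two factors $\Omega$. Then $\sigma R=R$, and the Bianchi identity states that $(1+\sigma)\at^2=\pm R\circ\at$; see \cite[\S\S 1.2, 2.1]{Kap}. Let $\sigma_i$ exchange the factors $i$ and $i+1$, and let $R_i$ be $R$ applied to the factor $i$. We obtain
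\begin{equation}\label{eq:bianchi}
(1+\sigma_i)\tau_j=\pm R_i\tau_{j-1}.
\end{equation}
Since $\tau_{k-1}=0$, the class $\tau_k$ is antisymmetric.

Let $R':\Omega\otimes\Omega\to\Omega[1]$ be the morphism that applies $R$ to the second factor and then uses $\Pi$ to contract the first factor with one of the two new ones. Naturality of the Atiyah class for the morphism $\Pi$ says that $\Pi$ kills the Atiyah class $R\otimes1+1\otimes R$ of $\Omega\otimes\Omega$. As $\Pi$ is skew, this means that $R'\sigma=R'$.

Write $\Pi_{ij}$ for the contraction of factors $i$ and $j$. If $j>i+1$, then (\ref{eq:bianchi}) gives
\[
\Pi_{ij}\tau_{k+1}+\Pi_{i,j-1}\tau_{k+1}=\pm\Pi_{ij}R_{j-1}\tau_k.
\]
The right-hand side is the symmetric morphism $R'$ applied to two factors of the antisymmetric class $\tau_k$, so it is zero. Thus every $\Pi_{ij}\tau_{k+1}$ with $i<j$ equals $\pm\Pi_{i,i+1}\tau_{k+1}$. By (\ref{eq:obstruction}), this is $\pm2\kappa_\lambda$ applied to the factor $i$ of $\tau_k$. Antisymmetrizing and summing over $i<j$, we find
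\begin{equation}\label{eq:const}
\iota_\Pi\ch_{k+1}(F)=c\,\iota_{\kappa_\lambda}\ch_k(F),
\end{equation}
where $c$ depends only on $k$.

\emph{Step 3.} Apply (\ref{eq:const}) to the $\cQ_{\lambda+\chi}$-module $\N(\chi)$, for $\chi\in\Lambda$. Twisting preserves $\ch_k$ and adds $\chi\wedge\ch_k$ to $\ch_{k+1}$. Subtracting and using (\ref{eq:linear}) gives
\[
\iota_\Pi(\chi\wedge\ch_k(F))=c\,\iota_{\kappa_\chi}\ch_k(F).
\]
Both sides are linear in $\chi$, and $\Lambda$ spans $\p$. So this also holds for $\chi=\lambda$. Comparing with (\ref{eq:const}) proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:positive}}
We may assume that $E$ is torsion-free. The sheaf $F=\N/\hbar\N$ is globally generated and supported over $\Ch(E)$. The right action on $E$ makes $\N$ a right $A(V)$-module, and
\[
[a,q\otimes e]=[a,q]\otimes e+q\otimes[a,e]\in\hbar\N .
\]
Hence $F$ carries operators $\nabla_f$, for $f\in\C[V]$, satisfying (\ref{eq:leibniz}).

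By Lemma \ref{lem:HC}, $S$ is the closure of a leaf, of codimension $2k>0$ say. Put $m=n-k$. Choose $f_1,\dots,f_{2m}\in\C[V]$ that are coordinates on $S$ at a general point. From now on we use only $F$, the operators $\nabla_{f_i}$, and $\N$ as a left module, so we may shrink $V$ around that point. We may then assume that
\begin{itemize}
\item $F$ is supported over $S$, and the fibres of $\rho$ over $S$ have dimension at most $k$;
\item $f=(f_i)$ is \'etale on $S$, and the matrix $(\{f_i,f_j\})$ is invertible on $V$.
\end{itemize}
Let $\xi_i$ be the Hamiltonian vector field of $f_i$ on $X_V$. The map $f:X_V\to\C^{2m}$ is smooth, and $\Theta$ is the orthogonal direct sum of $\ker df$ and the span of the $\xi_i$. Accordingly $\Pi=\Pi'+\sum c_{ij}\,\xi_i\wedge\xi_j$, where $\Pi'$ is tangent to the fibres of $f$ and non-degenerate on them.

Put $\beta=\ch_{k+1}(F)-\lambda\wedge\ch_k(F)$, with supports in $\rho^{-1}(S)$. The operator $\nabla_{f_i}$ shows that the contraction of $\at$ with $\xi_i$ vanishes. Also $\iota_{\xi_i}\lambda\in H^1(X_V,\cO)=0$. Therefore $\iota_{\xi_i}\beta=0$, and Lemma \ref{lem:index} gives $\iota_{\Pi'}\beta=0$.

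Let $T$ be a general fibre of $f$. It is smooth and symplectic of pure dimension $2k$, and it is Tor-independent of $F$. The scheme $Z=T\cap\rho^{-1}(S)$ is cut out by global functions and supported on finitely many fibres of $\rho$, so it is projective. Put $F'=F|_T$. The map $\iota_{\Pi'}:\Omega_T^{k+1}\to\Omega_T^{k-1}$ is an isomorphism, so
\begin{equation}\label{eq:onT}
\ch_{k+1}(F')=\lambda\wedge\ch_k(F')\quad\text{in }H^{k+1}_Z(T,\Omega_T^{k+1}).
\end{equation}

Some component of $\Supp F$ dominates $S$. It is tangent to the $\xi_i$, and it is coisotropic by Gabber's theorem \cite{Ga}. Its general tangent space therefore meets $\ker df$ in a coisotropic subspace, and its dimension is at least $2m+k$. It follows that $\Supp F'$ and $Z$ have dimension exactly $k$.

Let $H$ be a very ample line bundle on $X$. As $X$ is projective and birational over an affine variety, $H^{-1}$ has a non-zero section. Since $T$ is general, this section is not identically zero on any component of $T$. Choose a smooth projective compactification $\overline T$ of $T$. Extend $H$, and a set of line bundles forming a basis of $\p$, to $\overline T$. By excision, (\ref{eq:onT}) holds in $H^{k+1}(\overline T,\Omega^{k+1})$. Let $\gamma$ be the intersection of the support cycle of $F'$ with $k-1$ general members of $|H|$. It is a non-zero effective $1$-cycle contracted by $\rho$, and
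\[
\la\gamma,\lambda\ra=\int_{\overline T}\ch_{k+1}(F')H^{k-1}.
\]
The right-hand side is rational, and it is positive by Lemma \ref{lem:frobenius}.\qed

\section{Crossing a Wall}

\subsection{}
Let $C^\pm$, $\alpha$ and $\rho^\pm$ be as in (\ref{sub:contraction}). We use superscripts to distinguish sheaves on the two sides. The main results follow from the next proposition, which is proved in (\ref{sub:proofwall}).

\begin{prop}\label{prop:wall}
Let $\lambda\in\p$, and let $\chi\in\Lambda$ satisfy $\la\alpha,\chi\ra\le0$. Suppose that the graded spaces $H^\bullet(X^+,\W^+_{\lambda,\chi})$ and $H^\bullet(X^-,\W^-_{\lambda,\chi})$ are not isomorphic. Then
\begin{enumerate}[(i)]
\item $\la\alpha,\lambda\ra\in\Q_{<0}$;
\item $R^k\rho^+_*\W^+_{\lambda,\chi}\ne0$ for some $k\ge1$.
\end{enumerate}
\end{prop}

\subsection{The main results}
A general line segment from $-C$ to $C$ gives a sequence of adjacent chambers
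\begin{equation}\label{eq:gallery}
-C=C_0,\ C_1,\ \dots,\ C_N=C
\end{equation}
that crosses each wall exactly once. Let $\alpha_j\in\Delta$ be the form that is negative on $C_{j-1}$ and positive on $C_j$. It is positive on $C$.

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:gldim}]
Let $\lambda$ be dominant for $C$, and let $\chi\in\Lambda$ lie in $-C$. The line bundle $\cO(\chi)$ is ample on $X_{-C}$, so $\W_{\lambda,\chi}$ has no higher cohomology there. For each $j$ we have $\la\alpha_j,\chi\ra<0$ and $\la\alpha_j,\lambda\ra\notin\Q_{<0}$. By Proposition \ref{prop:wall}(i), the cohomology of $\W_{\lambda,\chi}$ does not change along (\ref{eq:gallery}). Hence $\W_{\lambda,\chi}$ has no higher cohomology on $X_C$. By Lemma \ref{lem:generators}, vanishing holds for $(\lambda,C)$.

Parts (i) and (ii) of the theorem now follow from Theorem \ref{thm:affinity}. Adding an ample class preserves dominance, so part (iii) follows from Proposition \ref{prop:shift}. Since every $\lambda$ is dominant for some chamber, Theorem \ref{thm:affinity} also gives the corollary.
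\end{proof}

\begin{cor}\label{cor:bound}
Choose an ample, globally generated class $\chi_C$ on each $X_C$. If $\U_\lambda$ has infinite global dimension, then for some $\alpha\in\Delta$ the number $\la\alpha,\lambda\ra$ is rational and
\[
0\le\la\alpha,\lambda\ra<n\max_C\,\la\alpha,\chi_C\ra .
\]
\end{cor}

\begin{proof}
Choose $C$ for which $\lambda$ is dominant. By Theorem \ref{thm:main}(ii) and (iii), $\lambda-n\chi_C$ is not dominant for $C$.
\end{proof}

\subsection{The failure of vanishing}
Dominance is sufficient for vanishing but not necessary. The next theorem shows that the exact condition can also be tested one wall at a time.

\begin{thm}\label{thm:pure}
The set of $\lambda$ such that vanishing fails for $(\lambda,C)$ is a union of hyperplanes $\{\mu:\la\alpha,\mu\ra=c\}$, with $\alpha\in\Delta$ positive on $C$ and $c\in\Q_{<0}$.
\end{thm}

\begin{proof}
For $\chi\in\Lambda$, let $\Sigma_\chi$ be the set of $\mu$ such that $\W_{\mu,\chi}$ has non-zero higher cohomology on $X_C$. The set in question is the union of the $\Sigma_\chi$.

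We first show that $\Sigma_\chi$ is closed. The spaces $M^i=H^i(\fX_C,\B_\chi[\hbar^{-1/d}])^{\C^\times}$ are filtered Harish-Chandra bimodules over the universal filtered quantization, which is a $\C[\p]$-algebra. By \cite[Proposition 2.6]{Lo2}, the set of $\mu$ with $M^i\ne\mathfrak m_\mu M^i$ is Zariski closed. If $M^i=\mathfrak m_\mu M^i$, then the $\mathfrak m_\mu$-adic completion of $M^i$ is zero. By the Artin--Rees lemma for central ideals, all Koszul homology of $M^i$ at $\mu$ then vanishes. The Koszul spectral sequence now shows that $\Sigma_\chi$ is the union of these closed sets over $i>0$.

Suppose that vanishing fails for $(\lambda,C)$. By Lemma \ref{lem:generators}, there is $\chi\in-C$ such that the cohomology of $\W_{\lambda,\chi}$ changes at some step of (\ref{eq:gallery}). Let $C^\pm$ and $\alpha$ belong to that step, so that both conclusions of Proposition \ref{prop:wall} hold. We show that vanishing fails on all of $\Upsilon=\lambda+\ker\alpha$.

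Let $\mu\in\Upsilon$. The wall is spanned by line bundles pulled back from $\fY'$, so $\mu-\lambda$ restricts to zero on $X_V^+$ for small $V$. By the uniqueness statements in (\ref{sub:quant}), $\B^+_{\mu,\chi}$ and $\B^+_{\lambda,\chi}$ are isomorphic there as sheaves of $\C[[\hbar]]$-modules. Hence $R^k\rho^+_*\W^+_{\mu,\chi}\neq0$.

Let $\mathscr G^i$ be the quotient by torsion of $R^i\rho^+_*\B^+_{\mu,\chi}$. Let $\theta\in\Lambda$ be the pull-back of an ample line bundle $L$ on $Y'$. The quantization of $\cO(\ell\theta)$ is free locally on $Y'$. So replacing $\chi$ by $\chi'=\chi+\ell\theta$ reglues $\mathscr G^i$ by the right action of lifts of the transition functions of $L^\ell$. In particular, it replaces $\mathscr G^i/\hbar$ by $(\mathscr G^i/\hbar)\otimes L^\ell$. For large $\ell$ these sheaves have no higher cohomology, and the one with $i=k$ has a non-zero section. The same then holds for the reglued $\mathscr G^i$. By the Leray spectral sequence, $H^k(X^+,\W^+_{\mu,\chi'})\neq0$.

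Now take $\mu$ very general in $\Upsilon$, so that $\la\alpha',\mu\ra\notin\Q$ for all $\alpha'\in\Delta\setminus\{\pm\alpha\}$. At each remaining wall of (\ref{eq:gallery}), label the sides so that $\la\alpha',\chi'\ra\le0$ and apply Proposition \ref{prop:wall}(i). We conclude that $\mu\in\Sigma_{\chi'}$. Thus the very general points of $\Upsilon$ lie in the countable union of the closed sets $\Sigma_{\chi'}$. One of these sets must contain $\Upsilon$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:wall}}\label{sub:proofwall}
The bundle $\cO(\chi)$ is $\rho^-$-nef, so neither $\B^-_\chi$ nor $\B^-_{\lambda,\chi}$ has higher direct images on $\fY'$. Moreover $\rho^-_*\B^-_\chi=\rho^+_*\B^+_\chi$, since both are direct images of the same bimodule on $\fY^\circ$. We obtain a triangle of complexes of bimodules on $\fY'$,
\[
R\rho^-_*\B^-_\chi\longrightarrow R\rho^+_*\B^+_\chi\longrightarrow\K,\qquad \K=\tau_{\ge1}R\rho^+_*\B^+_\chi .
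\]
The complex $\K$ is acyclic over $\fY^\circ$.

Choose a basis $t_1,\dots,t_r$ of $\p^*$ such that the line $t_1=\dots=t_{r-1}=0$ lies in no wall. Let the central elements $u_i=t_i-\hbar\la t_i,\lambda\ra$ act on the left. Let $\K'$ be the Koszul complex of $u_1,\dots,u_{r-1}$ on $\K$, and let $\K_\lambda$ be the cone of $u_r$ on $\K'$. The $u_i$ form a regular sequence on $\B^\pm_\chi$, so there is a triangle
\begin{equation}\label{eq:triangle}
R\rho^-_*\B^-_{\lambda,\chi}\longrightarrow R\rho^+_*\B^+_{\lambda,\chi}\longrightarrow\K_\lambda .
\end{equation}
By hypothesis, $\K_\lambda[\hbar^{-1}]$ is not acyclic.

For $V\subset\fY'$ affine open, put $D^i=H^i(V,\K')$ and $E^i=H^i(V,\K_\lambda)$. By (\ref{sub:coh})(a), these are finitely generated $A(V)$-modules, compatible with shrinking $V$. For $a\in A(V)$, the operator $\hbar^{-1}[a,-]$ is an endomorphism of the sheaf $\B^+_\chi$ over $V$ that commutes with the $u_i$. It therefore acts on $D^i$ and $E^i$, and these bimodules are Harish-Chandra. The $u_j$ act by zero on $E^i$.

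\subsection*{Claim 1}
If $i$ is minimal such that $E^i[\hbar^{-1}]\ne0$, then $E^{i+1}[\hbar^{-1}]\ne0$.

\medskip
Consider a point of $\fY'\setminus Y'$. Either one of $u_1,\dots,u_{r-1}$ is invertible near it, or it lies in $\fY^\circ$. In both cases $\K'$ is acyclic there. So $\Ch(D^j)\subset Y'$, and Lemma \ref{lem:HC} shows that $u_r$ is algebraic on $D^j[\hbar^{-1}]$. In particular, $u_r$ is injective on this space if and only if it is surjective. Invert $\hbar$ in the exact sequences
\[
0\to\mathrm{coker}(u_r|D^j)\to E^j\to\ker(u_r|D^{j+1})\to0 .
\]
The sequence for $j=i-1$ shows that $u_r$ is bijective on $D^i[\hbar^{-1}]$. The sequence for $j=i$ then shows that it is not injective on $D^{i+1}[\hbar^{-1}]$. So it is not surjective there, and the sequence for $j=i+1$ proves the claim.

\medskip
Choose $V$ such that $\bigcup_i\Ch(E^i)$ is non-empty, and let $S$ be a component of this set. By Lemma \ref{lem:HC}, $S$ has even codimension $2k$ in $Y'$. Since $S$ misses $\fY^\circ$, we have $k\ge1$. Shrink $V$ so that $\bigcup_i\Ch(E^i)=S$ and all fibres of $X^+_V\to Y'$ have dimension at most $k$. Let $Z^\pm\subset X_V^\pm$ be the preimages of $S$. They have codimension at least $k$.

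\subsection*{Claim 2}
The modules $E^{k-1}[\hbar^{-1}]$ and $E^k[\hbar^{-1}]$ are non-zero, and there is an $A(V)$-linear embedding
\begin{equation}\label{eq:embed}
E^{k-1}[\hbar^{-1}]\hookrightarrow\Gamma\big(X_V^-,\mathscr H^k_{Z^-}(\B^-_{\lambda,\chi})[\hbar^{-1}]\big).
\end{equation}

\medskip
For $j\ge1$ we have $E^j=H^j(X^+_V,\B^+_{\lambda,\chi})$, which vanishes for $j>k$. By Claim 1, the minimal $i$ with $E^i[\hbar^{-1}]\neq0$ is at most $k-1$. The complex $\K_\lambda[\hbar^{-1}]$ is acyclic on $V\setminus S$. Taking cohomology with supports in $S$ in (\ref{eq:triangle}) therefore gives an exact sequence
\[
H^i_{Z^+}(X^+_V,\B^+_{\lambda,\chi})[\hbar^{-1}]\longrightarrow E^i[\hbar^{-1}]\longrightarrow H^{i+1}_{Z^-}(X^-_V,\B^-_{\lambda,\chi})[\hbar^{-1}].
\]
The first term is zero by (\ref{sub:coh})(b). So the last term is non-zero, and (\ref{sub:coh})(b) forces $i=k-1$. The last term is then the right-hand side of (\ref{eq:embed}), because the lower local cohomology sheaves vanish. Together with Claim 1, this proves Claim 2.

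\subsection*{Conclusion of the proof}
Claim 2 remains valid for every smaller affine open set that meets $S$. The non-vanishing of $E^k[\hbar^{-1}]$ on all such sets gives part (ii).

Let $\N$ be the quotient by torsion of $\cQ^-_\lambda\otimes_{A(V)}E^{k-1}$. By adjunction, (\ref{eq:embed}) gives a non-zero map from $\N$ to $\mathscr H^k_{Z^-}(\B^-_{\lambda,\chi})[\hbar^{-1}]$. So $\N$ is non-zero over every open set that meets $S$, and $\rho^-(\Supp\N)=\Ch(E^{k-1})=S$. By Proposition \ref{prop:positive}, there is a non-zero effective $1$-cycle $\gamma$, contracted by $\rho^-$, with $\la\gamma,\lambda\ra\in\Q_{>0}$. By (\ref{sub:contraction}), $\gamma$ is a positive rational multiple of $-\alpha$. This proves part (i).\qed

\section{The Canonical Quantization}

\subsection{}
A proper non-zero ideal of $\U_\lambda$ gives a Harish-Chandra bimodule with small support. When $\Sec$ is exact, this bimodule survives localization, and Proposition \ref{prop:positive} constrains $\lambda$. Corollary \ref{cor:simple} is the case $\lambda=0$ of the following theorem, which also applies to every purely imaginary period.

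\begin{thm}
Suppose that no rational linear form on $\p$ takes a non-zero rational value at $\lambda$. Then $\U_\lambda$ is simple.
\end{thm}

\begin{proof}
Such a $\lambda$ is dominant for every chamber. Fix one, and use the contraction $\fX_C\to\fY$ with $V=\fY$. Suppose that $I\subset\U_\lambda$ is a non-zero proper two-sided ideal. Let $E$ be the $\hbar$-adic completion of the Rees algebra of $\U_\lambda/I$. It is a torsion-free quotient algebra of $\Gamma(X_C,\cQ_\lambda)[\hbar^{1/d}]$, and hence a Harish-Chandra $A(\fY)$-bimodule. The set $\Ch(E)$ is the zero set of $\mathrm{gr}\,I$, which is a non-empty proper closed subset of $Y$.

Let $\N$ be as in Proposition \ref{prop:positive}. It is a lattice in $\Loc(\U_\lambda/I)$. By Theorem \ref{thm:main}(i) and (\ref{eq:hat}),
\[
\Gamma(X_C,\N)[\hbar^{-1}]=\widehat\U_\lambda\otimes_{\U_\lambda}\U_\lambda/I=E[\hbar^{-1}].
\]
By (\ref{sub:coh})(a), it follows that $\Ch(E)\subset\pi(\Supp\N)$. Proposition \ref{prop:positive} now gives a $1$-cycle $\gamma$ with $\la\gamma,\lambda\ra\in\Q_{>0}$. This contradicts the hypothesis on $\lambda$.
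\end{proof}

\end{document}
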